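# Entanglement decay and classical simulation for measured random circuits on arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random quantum circuits are a standard model of generic quantum dynamics, and measuring their qubits can either destroy long-range entanglement or create it. Numerical work suggests that measured circuits remain weakly entangled and easy to simulate well beyond the point where their wires percolate. We prove such a statement for Haar random two-qubit gates in every architecture. The entanglement left after measurement is bounded by a sum over paths, with weight 2/3 for passing through a gate and 1/2 for reversing time direction at it. Consequently, every measurement rate above 5/11 gives an area law and exponential purification. The same inequality yields a polynomial-time classical sampler for these circuits, and for all random circuits of depth three. The latter result establishes, for qubits at depth three, the efficient simulability conjectured by Napp et al. (2022).

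## 1 Introduction

Circuits of random two-qubit gates appear in many parts of quantum science. In many-body physics they model chaotic dynamics, possibly interrupted by measurements. In complexity theory, sampling their outputs is a leading candidate for a task that separates quantum from classical computers. In both settings, a basic question is how far entanglement extends after many qubits have been measured.

When each qubit is measured with probability $p$ at each time step, a transition from volume-law to area-law entanglement is expected as $p$ increases (Li et al., 2018; Skinner et al., 2019). It is accompanied by a transition in the time needed to purify a mixed input (Gullans and Huse, 2020). The usual rigorous argument for the area law shows that the unmeasured wires do not percolate. This requires $p>1/2$ in one dimension, and $p>2/3$ if nothing is assumed about the geometry. Simulations in one dimension put the transition near $0.17$ (Zabalo et al., 2020). Replica calculations go beyond percolation, but rely on an uncontrolled analytic continuation (Bao et al., 2020; Jian et al., 2020). On trees there are explicit recursions, developed by Nahum et al. (2021) for forced outcomes and by Feng et al. (2023) for Born outcomes. These recursions use the fact that different branches of a tree are not entangled with each other.

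A second line of work concerns shallow circuits that are measured only at the end. Two layers of gates are easy to simulate, whereas exact simulation of three layers is hard in the worst case (Terhal and DiVincenzo, 2004). Nearly exact computation of output probabilities remains hard for random gates (Movassagh, 2023). Napp et al. (2022) proved that approximate sampling is nevertheless easy for a specially stretched architecture of depth three. They conjectured that sufficiently shallow random circuits are easy more generally, and gave numerical evidence for the two-dimensional brickwork architecture of depth three. In the other direction, long-range entanglement after measurement has been proved for certain other constant-depth families (Bene Watts et al., 2025; McGinley et al., 2025).

For classical spin systems, there are established ways to pass from trees to general graphs. Fisher (1967) bounded Ising correlations by sums over self-avoiding walks. Weitz (2006) and Gamarnik and Katz (2012) turned recursions over smaller graphs into polynomial-time algorithms. The quantum obstacle is that the neighbors of a deleted gate can be in an arbitrary entangled state.

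We overcome this obstacle with an inequality showing that the coefficients of the linearized tree recursion remain valid for entangled neighbors. It gives the bound $5/11$ and a polynomial-time sampler, with no assumption on dimension, girth or locality. We know of no published explicit bound of this kind below the percolation threshold, and no previous efficient sampler for all depth-three architectures. The quadratic forms in our inequality resemble the shadow overlap of Huang et al. (2024). The outer loop of our sampler is the gate-by-gate method of Bravyi et al. (2022).

Section 2 introduces the model, the recursion and the algorithm. Section 3 states the guarantees, and Section 4 discusses their limits. The Appendix contains the proofs.

## 2 Tensor networks for measured random circuits

An architecture has $n$ qubits and $T$ layers. Each layer is an arbitrary collection of disjoint pairs of qubits, and each pair receives an independent Haar random gate from $U(4)$. The input is $|0^n\rangle$ unless stated otherwise. Measurements are in the basis $e_0,e_1$, and outcomes follow the Born rule. The *output distribution* $P$ is the joint law, for a given circuit, of the intermediate outcomes and a final measurement of all qubits.

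We consider two alternative assumptions.

- **A1.** Between consecutive layers, each qubit is measured with a fixed probability $p>5/11$. These choices are independent of each other and of the gates.
- **A2.** $T=3$ and there are no intermediate measurements.

### 2.1 The network model

A *network* $N$ is a finite set of gates, each with two input legs and two output legs. Some disjoint pairs of legs on distinct gates are joined by *bonds*. Every remaining leg is either *open* or *closed*.

Given unitaries $U=(U_g)$, place the tensor $U_g/2$ at gate $g$. Contract each bond with $\sqrt2(e_0\otimes e_0+e_1\otimes e_1)$ and each closed leg with $\sqrt2e_0$. The result is a vector $\Psi_N(U)$ on the open legs. The entries of $U_g/2$ are uncorrelated with variance $1/16$, so $\mathbb E\|\Psi_N\|^2=1$. The *Born law* of the network has density $\|\Psi_N\|^2$ with respect to Haar measure. Expectations over networks refer to Haar measure unless we call them Born averages.

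A measured circuit defines a network as follows. A *wire* is a maximal gate-free segment of the history of a qubit. Unmeasured wires between two gates are bonds, and legs on unmeasured final wires are open. Legs on initial or measured wires are closed. We absorb each outcome into the adjacent gates by bit flips. For every fixed outcome string this preserves Haar measure. Hence the modified gates have the Born law, and the state of the open legs after measurement is $\Psi_N/\|\Psi_N\|$.

### 2.2 A recursion for the impurity

Let $d(x,x')$ be the squared distance from $x'$ to the span of $x$. For a matrix $\rho\succeq0$, define its *impurity* by

$$h(\rho)=\mathbb E\,d(\xi,\xi'),\tag{2.1}$$

where $\xi,\xi'$ are independent centered circular complex Gaussian vectors with covariance $\rho$. This function is homogeneous of degree one and vanishes on matrices of rank one. Averaging over $\xi'$ first shows that

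$$h(\rho)\ge \operatorname{tr}\rho-\lambda_{\max}(\rho).\tag{2.2}$$

A network is *rooted* if one open leg is distinguished. Write $J(N)=\mathbb E\,h(\rho_{\rm root})$, where $\rho_{\rm root}$ is the reduction of $\Psi_N\Psi_N^*$ to that leg. By homogeneity, $J(N)$ is the Born average of the impurity of the root qubit.

Suppose that the gate $g$ carrying the root has no other open leg. Label the two legs on the opposite side of $g$ by $1,2$, and the other leg on the root's side by $3$. Set

$$w_1=w_2=\tfrac23,\qquad w_3=\tfrac12 .$$

Let $\psi$ be the vector of the network with $g$ removed. The legs formerly bonded to $g$ become open and inherit the labels $1,2,3$. For each closed leg of $g$, we append a factor $e_0$ with that label. Then $\mathbb E\|\psi\|^2=1$ and

$$\Psi_N=\sqrt2\,X_{U_g}\psi,\qquad (X_W\psi)_k=\sum_{j=0}^3\sum_{i=0}^1W_{(i,k),j}\,\psi_{j,i}.\tag{2.3}$$

Here $j$ indexes qubits $1,2$ and $i$ indexes qubit $3$. We have permuted legs and transposed $U_g$ if necessary, which preserves Haar measure.

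For each bonded leg $i$ of $g$, define a smaller network $N_i$, rooted at the other end of that bond.

- If $i\in\{1,2\}$, delete $g$ and close the other legs that were bonded to it.
- If $i=3$, keep $g$ and close both its leg $3$ and the old root.

Let $v$ range over a random orthonormal basis of the two qubits other than $i$. For $i=1,2$ this is a product of two independent Haar bases, and for $i=3$ it is a Haar basis of $\mathbb C^4$. Let $R_v$ denote contraction with $v$. For bonded $i$,

$$R_v\psi=t_v\Psi_{N_i}(U^v),\qquad \sum_v|t_v|^2=1,\tag{2.4}$$

where $U^v$ is a list of independent Haar gates that is independent of the scalar $t_v$.

To see this for $i=1,2$, absorb each factor of $v$ into the adjacent gate by a one-qubit rotation. This contributes $1/\sqrt2$ to $t_v$. A factor that meets an appended $e_0$ contributes its first coordinate instead. The same argument works for any fixed product basis. For $i=3$, replace $U_g$ by the unitary whose rows are the basis vectors, with $v$ first, and take $t_v=1/2$. In neither case does $U^v$ involve the original $U_g$.

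Put $D_i(\rho)=\mathbb E\sum_vh(R_v\rho R_v^*)$. Our main inequality, proved in the Appendix, holds for every $\rho\succeq0$ on three qubits:

$$2\,\mathbb E_W\,h(X_W\rho X_W^*)\le \tfrac23D_1(\rho)+\tfrac23D_2(\rho)+\tfrac12D_3(\rho),\tag{2.5}$$

where $W$ is Haar random. We also need its companion for two qubits,

$$h(\rho)\le D_1(\rho)+D_2(\rho),\tag{2.6}$$

where $D_i$ is now defined using a Haar basis of the single other qubit.

### 2.3 Simulation

A recursion that estimates pure states directly would have to reconcile inconsistent estimates from the networks $N_i$. We instead pass linear upper bounds on the impurity, taken from

$$\mathcal K=\{K\succeq0:\ \operatorname{tr}(K\rho)\ge h(\rho)\text{ for all }2\times2\text{ matrices }\rho\succeq0\}.$$

The aim is to find $K\in\mathcal K$ for which $\Psi_N^*K\Psi_N$ is small.

Fix $\eta>0$. Lemma A.3 provides lists $\mathcal B_i$, each of $M=M(\eta)$ bases, that can replace the random bases in (2.5) at the cost of a factor $1+\eta$. Fix a tolerance $\delta\in(0,1)$ and set $\gamma=\delta^2/200$. For a network whose only open leg is the root, the procedure $\mathrm{Bound}(N,U,\ell)$ is as follows.

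1. If $\ell=0$, return $I/2$.
2. Rotate the bases in $\mathcal B_3$ by a common, fresh Haar unitary. For each bonded leg $i$ and each vector $v$ of each basis in $\mathcal B_i$, compute $K_v=\mathrm{Bound}(N_i,U^v,\ell-1)$. Form
$$H=\frac{1+\eta}{M}\sum_{i\text{ bonded}}w_i\sum_vR_v^*K_vR_v .$$
3. Let $\mathcal V\subseteq\mathbb C^8$ be the subspace in which the closed legs of $g$ equal $e_0$. Write $K_\rho(W)=\nabla h(X_W\rho X_W^*+\gamma I)$. By grid search, find a density matrix $\rho$ on $\mathcal V$ such that
$$G(\rho):=2\,\mathbb E_W[X_W^*K_\rho(W)X_W]\preceq H+\delta I\quad\text{on }\mathcal V.\tag{2.7}$$
4. Return $K_\rho(U_g)$.

For a network with exactly two open legs, we form $H$ in the same way from the finite version of (2.6), with both weights equal to one. We estimate its normalized state by a unit eigenvector of $H$ for the smallest eigenvalue.

The sampler maintains a bit string, initially $0^n$, and processes the circuit in order. At a measurement, it records the current bit of the measured qubit. At a gate, it estimates the state of the gate's two outputs, conditional on the record and on all other current bits. It then resamples these two bits from the estimate.

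## 3 Theoretical properties

A *trail* of length $\ell$ enters a network at the root and crosses $\ell$ distinct bonds in succession. Its weight $w(\Gamma)$ has one factor for each departure from a gate. The factor is $2/3$ if the trail leaves on the side opposite to its entry, and $1/2$ if it leaves on the same side. Let $Z_\ell$ be the total weight of the trails of length $\ell$, with $Z_0=1$.

**Theorem 3.1.** *For every rooted network,*
$$J(N)\le\frac12\sum_\Gamma w(\Gamma),$$
*where the sum is over trails ending at a gate that has an open leg other than the root. If every such gate is at least $\ell$ bonds from the root's gate, then $J(N)\le Z_\ell/2$.*

The three weights at a gate add up to $11/6$. This is the source of the constant in A1, since $\frac{11}6(1-p)<1$ exactly when $p>5/11$.

For a set $A$ of qubits, let $S(A)$ be the von Neumann entropy of its final state given the intermediate outcomes. Let $k_t(A)$ count the gates in layer $t$ that have exactly one qubit in $A$.

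**Corollary 3.1.1.** *Under A1, there are constants $C,c>0$ depending only on $p$ such that, for every architecture and every $A$,*
$$\mathbb E\,S(A)\le C\sum_{t=1}^Tk_t(A)\,e^{-c(T-t)}.$$
*If the input is maximally mixed instead, the expected entropy of the whole final state is at most $Cne^{-cT}$. The expectations are over gates, measurement locations and outcomes.*

When the gates act along the edges of a graph, the first bound is at most a constant times the edge boundary of $A$, uniformly in $T$. This is the area law. The second bound gives purification in $O(\log n)$ layers.

At depth three, the initial state and the final measurements already close enough legs to make the trail sums decay.

**Corollary 3.1.2.** *Under A2, measure any set of output qubits. Suppose that the last gate of an unmeasured qubit is at least $\ell$ bonds from the last gate of every other unmeasured qubit. Then the smaller eigenvalue of its state has expectation at most $2(11/12)^{\ell/2}$.*

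On a graph of exponential growth, such decay does not by itself give an efficient algorithm, because a ball of logarithmic radius can contain the whole circuit. The procedure of Section 2.3 never contracts such a ball.

**Theorem 3.2.** *Assume A1 or A2, and let $\varepsilon\in(0,1)$. Given the circuit, the sampler runs in time polynomial in $n$, $T$ and $1/\varepsilon$. Its output law $\widehat P$ satisfies*
$$\mathbb E\,\|\widehat P-P\|_{TV}\le\varepsilon,$$
*where the expectation is over gates and measurement locations. The polynomial does not depend on the architecture.*

By Markov's inequality, the sampler therefore achieves any inverse-polynomial error on all but an inverse-polynomial fraction of circuits. The probabilities of typical outcomes can also be computed.

**Corollary 3.2.1.** *Under A1 or A2, given the circuit and an outcome $z$ drawn from $P$, one can compute $P(z)$ within a factor $1\pm\varepsilon$ in time polynomial in $n$, $T$ and $1/\varepsilon$. The overall failure probability is at most $\varepsilon$.*

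**Example (a chain of gates).** Suppose that two of the three qubits in (2.5) are in the state $e_0$. The proof of Lemma A.2 shows that (2.5) is then an equality. Now consider a chain of gates with one open leg at each end and all side legs closed. Its value of $J$ is exactly one half of the product of the weights at all its gates. Hence neither $2/3$ nor $1/2$ can be lowered in Theorem 3.1.

## 4 Discussion

We have bounded the entanglement in a measured Haar circuit by a sum over trails, and converted the underlying inequality into a sampling algorithm. Both results hold in every architecture. In one dimension, the unmeasured wires percolate for $5/11<p<1/2$, so the area law extends over an explicit part of the percolating regime.

We do not locate the transition on any lattice. The recursion deletes gates as it proceeds, and counting only the trails that survive these deletions should improve the constant for specific lattices. The exponent in our running time is large, so the algorithm is not intended for practical use. At depth four the trail sums can grow exponentially, and our argument gives no general conclusion. Finally, Lemma A.2 uses formulas special to $U(4)$, and we have not proved its analogue for larger local dimension.

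## A Proofs of the theorems

We begin with three lemmas. The first collects the properties of $h$ for one qubit.

**Lemma A.1.** *On positive semidefinite $2\times2$ matrices, $h$ is continuous, concave and increasing, and $h(\rho)\le\sqrt{\det\rho}\le\frac12\operatorname{tr}\rho$. For $\sigma\succ0$, we have $\nabla h(\sigma)\in\mathcal K$. If $0\preceq\sigma\preceq2I$ and $0<\gamma\le1$, then*
$$\operatorname{tr}\nabla h(\sigma+\gamma I)\le\sqrt{3/\gamma},\qquad h(\sigma+\gamma I)\le h(\sigma)+2\sqrt{3\gamma}.$$

*Proof.* In $\mathbb C^2$ we have $d(x,x')=|\det(x,x')|^2/\|x\|^2$ for $x\ne0$. Let $y$ be a uniform unit vector, and let $\rho\succ0$ have eigenvalues $\lambda_0,\lambda_1$. Then
$$h(\rho)=\mathbb E\frac{\det\rho}{y^*\rho y}=\mathbb E\frac1{y^*\rho^{-1}y}=\lambda_0\lambda_1\frac{\log\lambda_0-\log\lambda_1}{\lambda_0-\lambda_1}.$$
The logarithmic mean is at least the geometric mean. This gives the upper bound and continuity at singular matrices. Concavity and monotonicity follow from $1/(y^*\rho^{-1}y)=\min\{x^*\rho x:y^*x=1\}$.

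Homogeneity gives $\operatorname{tr}(\sigma\nabla h(\sigma))=h(\sigma)$. Together with concavity, this shows that $\nabla h(\sigma)\in\mathcal K$. It also gives $\operatorname{tr}\nabla h\le h/\lambda_{\min}\le\sqrt{\lambda_{\max}/\lambda_{\min}}$. The last claim follows by integrating along $\sigma+sI$. ∎

For $\psi,\chi\in\mathbb C^D\otimes\mathbb C^2$, viewed as $D\times2$ matrices, define
$$F=\mathbb E\,d(\psi\omega,\chi\omega),\qquad F'=\mathbb E\,d(\psi^\top\omega',\chi^\top\omega'),$$
where $\omega\in\mathbb C^2$ and $\omega'\in\mathbb C^D$ are standard complex Gaussian vectors. Equivalently, $F$ and $F'$ equal $\mathbb E\sum_vd(R_v\psi,R_v\chi)$ for a Haar basis of the second and the first factor, respectively. When $D=4$, also put $L=2\,\mathbb E\,d(X_W\psi,X_W\chi)$.

**Lemma A.2.** *Let $\psi\ne0$. Then $d(\psi,\chi)\le F+F'$ for $D\in\{2,4\}$, and $L\le\frac23F+\frac12F'$ for $D=4$.*

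*Proof. Step 1: diagonalization.* All four quantities are Hermitian forms in $\chi$. They are unchanged by rescaling $\psi$, by adding a multiple of $\psi$ to $\chi$, and by applying a common unitary on either factor. We may therefore assume that $\chi\perp\psi$ and
$$\psi=\sqrt{\lambda_0}E_{00}+\sqrt{\lambda_1}E_{11},\qquad\lambda_0+\lambda_1=1,$$
where the $E_{ji}$ are matrix units. By dominated convergence, it is enough to treat $\lambda_0,\lambda_1>0$.

An orthonormal basis of $\psi^\perp$ consists of the $E_{ji}$ with $j\ne i$ and of $\chi_*=\sqrt{\lambda_1}E_{00}-\sqrt{\lambda_0}E_{11}$. The local diagonal unitaries $E_{ji}\mapsto\zeta_j\bar\zeta_iE_{ji}$, with $|\zeta_j|=1$, fix $\psi$ and act on these basis vectors by distinct characters. Thus all four forms are diagonal in this basis. By symmetry, it suffices to check $E_{10}$, $E_{20}$ and $\chi_*$.

*Step 2: the forms $F$ and $F'$.* Put
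$$Q=\lambda_0|\omega_0|^2+\lambda_1|\omega_1|^2,\qquad \mu=\mathbb E\frac{|\omega_0\omega_1|^2}{Q},\qquad r=\mathbb E\frac{\lambda_1|\omega_1|^2}{Q}.$$
Substitution into the definition of $d$ gives the following values.

| $\chi$ | $F$ | $F'$ |
|---|---|---|
| $E_{10}$ | $1-\lambda_1\mu$ | $1-\lambda_0\mu$ |
| $E_{20}$ | $1$ | $r$ |
| $\chi_*$ | $\mu$ | $\mu$ |

The variable $s=(|\omega_0|^2-|\omega_1|^2)/\|\omega\|^2$ is uniform on $[-1,1]$ and independent of $\|\omega\|$. With $\beta=\lambda_0-\lambda_1$, it follows that
$$\mu=\mathbb E\frac{1-s^2}{1-\beta^2s^2},\qquad 1-\mu=4\lambda_0\lambda_1\,\mathbb E\frac{s^2}{1-\beta^2s^2}.$$
Using also $Q\le\|\omega\|^2$, we obtain
$$\mu\ge\tfrac23,\qquad1-\mu\ge\tfrac43\lambda_0\lambda_1,\qquad r\ge\tfrac12\lambda_1.\tag{A.1}$$
Each row of the table therefore sums to at least one, which proves the first inequality.

*Step 3: averaging over the gate.* Let $u_{ji}=X_WE_{ji}\in\mathbb C^2$, the $i$-th half of column $j$ of $W$. Write
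$$x=X_W\psi=\sqrt{\lambda_0}u_{00}+\sqrt{\lambda_1}u_{11},\qquad a=\|u_{00}\|^2,\qquad b=\|u_{11}\|^2=1-\|u_{10}\|^2,$$
and set $\tau=\lambda_1b/(\lambda_0a)$. A hat will denote normalization.

Given the top two rows of $W$, the direction of $u_{11}$ is uniform. The first coordinate of a uniform unit vector in $\mathbb C^2$ is uniform on the unit disc. The conditional mean of $1-|\hat u_{00}^*\hat x|^2$ is therefore
$$\varphi(\tau)=\frac{4\tau}{3\pi}\int_0^\pi\frac{\sin^4t\,dt}{1+\tau+2\sqrt\tau\cos t}=\begin{cases}\tau/2-\tau^2/6,&\tau\le1,\\[2pt] 1/2-1/(6\tau),&\tau\ge1.\end{cases}$$
For $\tau<1$, the integral follows from $\sin^4t=\frac38-\frac12\cos2t+\frac18\cos4t$ and the Fourier series of the Poisson kernel. The other case follows from $\varphi(\tau)=\tau\varphi(1/\tau)$. With $\theta=1-2\varphi(\tau)$, these formulas give
$$0\le\theta\le\min\Big\{1,\frac1{3\tau}\Big\},\qquad1-\theta\le\tau,\qquad\varphi(\tau)\le\frac{2\tau}{3(1+\tau)}.\tag{A.2}$$

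By phase symmetry, the conditional mean of $\hat x\hat x^*$ is $\theta\hat u_{00}\hat u_{00}^*+\varphi(\tau) I$. Hence
$$L(E_{j0})=\tfrac12+\mathbb E[\theta\Delta_j],\qquad\Delta_j=\|u_{j0}\|^2-2|\hat u_{00}^*u_{j0}|^2.\tag{A.3}$$
Since $\sum_ju_{j0}u_{j0}^*=I$ and $\Delta_0=-a$, we have $\Delta_1+\Delta_2+\Delta_3=a$.

The Gram matrix of a $2\times2$ corner of a Haar unitary in $U(4)$ is uniform on the Hermitian matrices between $0$ and $I$. This is the Jacobi ensemble with both exponents zero (Collins, 2005). Consequently, $(a,b,z)$ with $z=|u_{00}^*u_{10}|^2$ has constant density $12$ on
$$0\le a,b\le1,\qquad0\le z\le\min\{a(1-b),(1-a)b\}.$$
Thus $\Delta:=\mathbb E[\Delta_1\mid a,b]=(1-b/a)_+$. On $\{b<a\}$ the density of $(a,b)$ is $12(1-a)b$, and integration gives
$$\mathbb E\Delta=\tfrac16,\qquad\mathbb E[\Delta\,a/b]=\tfrac12,\qquad\mathbb E[\Delta\,b/a]=\tfrac1{12}.\tag{A.4}$$

*Step 4: the three comparisons.* For $E_{10}$, equations (A.1)–(A.4) give
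$$L\le\tfrac12+\tfrac16\min\{1,\lambda_0/\lambda_1\},$$
$$\tfrac23F+\tfrac12F'=\tfrac12+\tfrac{\lambda_0}6+(1-\mu)\big(\tfrac23-\tfrac{\lambda_0}6\big)\ge\tfrac12+\tfrac16\lambda_0(1+4\lambda_1).$$
If $\lambda_1\le\frac12$, then $\lambda_0(1+4\lambda_1)=1+3\lambda_1-4\lambda_1^2\ge1$. If $\lambda_1\ge\frac12$, then $1+4\lambda_1\ge1/\lambda_1$. The required inequality holds in both cases.

For $E_{20}$, exchangeability of columns $2$ and $3$ gives
$$L=\tfrac12+\tfrac12\mathbb E[\theta(a-\Delta)]\le\tfrac23+\tfrac12\mathbb E[(1-\theta)\Delta].$$
The last expectation is at most $\min\{\frac16,\frac{\lambda_1}{12\lambda_0}\}\le\lambda_1/4\le r$. Hence $L\le\frac23+\frac r2$, as required.

For $\chi_*$, we have $|\det(x,X_W\chi_*)|=|\det(u_{00},u_{11})|$. Therefore
$$L=\frac{2\,\mathbb E[a\varphi(\tau)]}{\lambda_1}\le\frac43\,\mathbb E\frac{ab}{\lambda_0a+\lambda_1b}\le\frac43\,\mathbb E[\lambda_0b+\lambda_1a]=\frac23\le\frac76\mu .$$
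This proves the second inequality.

Finally, (A.3) gives $L(E_{10})=\frac23$ when $\lambda_0=1$, and $L(E_{10})=\frac12$ when $\lambda_0=0$. These are the equality cases used in the Example. ∎

**Lemma A.3.** *Inequalities (2.5) and (2.6) hold. For every $\eta>0$, they remain true when the random bases are replaced by averages over suitable lists of $M(\eta)$ bases of the same kind, provided the right sides are multiplied by $1+\eta$. The list $\mathcal B_3$ may be rotated by any common unitary.*

*Proof.* For three-qubit vectors with $\psi\ne0$, let $d_i=\mathbb E\sum_vd(R_v\psi,R_v\chi)$, using the bases that define $D_i$. Then $F'=d_3$. Applying Lemma A.2 with $D=2$ after contracting qubit $3$ gives $F\le d_1+d_2$. Thus
$$\sum_iw_id_i\ge\max\{L,\tfrac12d(\psi,\chi)\}.\tag{A.5}$$
For every matrix $R$ we have $h(R\rho R^*)=\mathbb E\,d(R\xi,R\xi')$. Substituting $(\psi,\chi)=(\xi,\xi')$ in (A.5) and averaging proves (2.5). Lemma A.2 with $D=2$ gives (2.6) in the same way.

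For unit vectors $\psi,\chi$, the sum $\sum_vd(R_v\psi,R_v\chi)$ lies in $[0,1]$. It is jointly semialgebraic in $\psi$, $\chi$ and the basis. A bounded semialgebraic family has finite VC-subgraph dimension, and so obeys the uniform law of large numbers (Goldberg and Jerrum, 1995; van der Vaart and Wellner, 1996). Hence there are finite lists whose averages $\tilde d_i$ satisfy
$$|\tilde d_i-d_i|\le\frac{\eta}{4(1+\eta)}$$
for all unit $\psi,\chi$. A common rotation of $\mathcal B_3$ preserves this property.

When $\chi\perp\psi$, (A.5) gives $\sum_iw_id_i\ge\frac12$, and therefore $(1+\eta)\sum_iw_i\tilde d_i\ge\sum_iw_id_i$. Scaling and adding multiples of $\psi$ extend this to all $\chi$. Gaussian averaging then gives the finite version of (2.5). The two-qubit case is identical, using $F+F'\ge1$. ∎

**Proof of Theorem 3.1.** By Lemma A.1, $J(N)\le\frac12$ always. If $g$ has another open leg, this is the contribution of the trail of length zero.

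Otherwise, let $\rho$ be the reduction of $\psi\psi^*$ to qubits $1,2,3$. It is independent of $U_g$, so (2.3) and (2.5) give $J(N)\le\sum_iw_i\mathbb E D_i(\rho)$. If leg $i$ is closed, then $R_v\rho R_v^*$ has rank at most one and $D_i(\rho)=0$. If it is bonded, (2.4) gives $\mathbb E D_i(\rho)=J(N_i)$. Hence
$$J(N)\le\sum_{i\text{ bonded}}w_iJ(N_i).$$
Each $N_i$ has fewer bonds than $N$. Prefixing a trail of $N_i$ with the bond at leg $i$ gives a trail of $N$ and multiplies its weight by $w_i$. The first claim follows by induction on the number of bonds. The second follows by iterating $\ell$ times and then using $J\le\frac12$. ∎

**Proof of Corollary 3.1.1.** We first bound the effect of closing a wire on the Born average of the entanglement entropy across a fixed partition of the open legs. Closing an open leg amounts to measuring it. This changes the average by at most $\log2$, since the change is a Holevo information about one bit.

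For a bond, cut it into two open legs, and call this pair $Y$. Measuring $Y$ in the Bell basis recovers the original network in Born law, because the outcomes differ by Pauli matrices that can be absorbed into a gate. Measuring $Y$ in the computational basis gives the network with both legs closed.

Either measurement lowers the average entropy of one side of the partition by its Holevo information about the outcome. That information is nonnegative. It is at most the entropy of all the original open legs, which equals $S(Y)$. The two averages therefore differ by at most the Born average of $S(Y)$.

A two-qubit state has entropy at most $3\sqrt{1-\lambda_{\max}}$. By (2.2), (2.6) and Jensen's inequality, the difference is at most
$$3\sqrt{J(N')+J(N'')},\tag{A.6}$$
where $N'$ and $N''$ each have one leg of $Y$ as the root and the other closed.

We now average over measurement locations. For a maximally mixed input, purify each qubit with a reference, so that unmeasured initial wires give open legs. Put $\nu(t)=T-t$ for the first claim, and $\nu(t)=\min\{t-1,T-t\}$ for the second. Call a possible measurement location a *slot*, and fix $\alpha>1$ with $\alpha(1-p)<6/11$.

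Consider a possible trail of length $\ell$ from layer $t$, together with a wire giving an open leg at its last gate. Together they contain at least $\max\{\ell,\nu(t)\}$ slots. These are all unmeasured with probability at most $\alpha^{-\nu(t)}(\alpha(1-p))^\ell$. The possible trails of length $\ell$ have total weight at most $(11/6)^\ell$. The sum in Theorem 3.1 thus has expectation at most $C\alpha^{-\nu(t)}$, and closing further wires only decreases it.

Suppose that a wire has $j$ slots and that its time span includes layer $t$. It is unmeasured with probability $(1-p)^j\le\alpha^{-j}$, independently of the other wires. If it joins two gates, the values of $\nu$ at its ends are at least $\nu(t)-j$. If it would give an open leg, then $j\ge\nu(t)$. By (A.6) and Jensen's inequality, closing it changes the expected entropy by at most $C\alpha^{-\nu(t)/2}$.

For the first claim, successively close the four wires at every gate counted by some $k_t(A)$. The resulting state is a product across $A$ and its complement, so summing the changes proves the bound.

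For the second claim, we may assume $T\ge2$. Close the $n$ wires that pass from layer $\lfloor T/2\rfloor$ to the next layer. This separates the references from the final qubits. A qubit that meets no gate contributes $(1-p)^{T-1}\log2$, which obeys the same bound. ∎

**Proof of Corollary 3.1.2.** Gates in layer $1$ have no bonds at their inputs, and gates in layer $3$ have none at their outputs. A trail that enters such a gate by a bond has at most one continuation, of weight $\frac12$. No bond joins two gates of layer $2$. After the first bond, every two further steps therefore multiply the total weight by at most $\frac{11}6\cdot\frac12=\frac{11}{12}$. It follows that
$$Z_\ell\le4\,(11/12)^{\ell/2}.\tag{A.7}$$
Now apply Theorem 3.1 and (2.2). ∎

**Proof of Theorem 3.2.** *Step 1: the search succeeds.* Every returned matrix belongs to $\mathcal K$ by Lemma A.1. Closed legs contribute zero to the right side of (2.5) when $\rho$ is supported on $\mathcal V$. Lemma A.3 therefore gives
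$$\operatorname{tr}(H\rho)\ge2\,\mathbb E_Wh(X_W\rho X_W^*)\tag{A.8}$$
for every density matrix $\rho$ on $\mathcal V$.

The function $f(\rho)=2\,\mathbb E_Wh(X_W\rho X_W^*+\gamma I)$ is differentiable with gradient $G(\rho)$. Let $\rho_*$ maximize $f(\rho)-\operatorname{tr}(H\rho)$ over density matrices on $\mathcal V$. On $\mathcal V$, we have
$$\lambda_{\max}(G(\rho_*)-H)\le\operatorname{tr}[(G(\rho_*)-H)\rho_*]\le f(\rho_*)-\operatorname{tr}(H\rho_*)\le4\sqrt{3\gamma}\le\delta/2 .$$
The first inequality is the optimality condition. The second uses $\nabla h\succeq0$ and $\operatorname{tr}(\sigma\nabla h(\sigma))=h(\sigma)$. The third uses Lemma A.1 and (A.8).

The integral formula for $h$ shows that $K_\rho(W)$ is Lipschitz in $(\rho,W)$, with a constant polynomial in $1/\gamma$. Both variables range over compact sets of fixed dimension. A grid for $\rho$ and a quadrature rule for $W$, each of size polynomial in $1/\delta$, therefore find a solution of (2.7).

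*Step 2: the error of the recursion.* Let $\mathcal E(N,\ell)=\mathbb E[\Psi_N^*K\Psi_N]$, where $K$ is the returned matrix. The expectation includes the random rotations. We have $\mathcal E(N,0)=\frac12$. The vector $\psi$, the matrix $H$ and the selected $\rho$ are jointly independent of $U_g$. By (2.3), (2.7) and (2.4),
$$\mathcal E(N,\ell)\le\delta+\mathbb E[\psi^*H\psi]=\delta+(1+\eta)\sum_{i\text{ bonded}}w_i\,\mathcal E(N_i,\ell-1).$$
Iteration gives
$$\mathcal E(N,\ell)\le\delta\sum_{j<\ell}(1+\eta)^jZ_j+\tfrac12(1+\eta)^\ell Z_\ell .$$

The networks used by the sampler come from initial segments of the circuit. They satisfy $\mathbb E Z_j\le4\kappa^j$ for some $\kappa<1$. Under A1 we may take $\kappa=\frac{11}6(1-p)$, because a trail uses distinct wires. Under A2 we may take $\kappa=\sqrt{11/12}$, by (A.7). Fix $\eta$ with $\kappa_1=(1+\eta)\kappa<1$. After averaging over measurement locations, $\mathcal E(N,\ell)$ is at most $C(\delta+\kappa_1^\ell)$.

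*Step 3: two open legs.* Let $\hat\Psi$ be the true normalized state and $\phi$ its estimate. The finite version of (2.6), together with (2.2), gives $\operatorname{tr}(H\rho)\ge\operatorname{tr}\rho-\lambda_{\max}(\rho)$ for all $\rho\succeq0$. Taking $\rho=\hat\Psi\hat\Psi^*+\phi\phi^*$ yields
$$1-|\phi^*\hat\Psi|\le\hat\Psi^*H\hat\Psi+\phi^*H\phi\le2\hat\Psi^*H\hat\Psi .$$
The trace distance between the two states is thus at most $2(\hat\Psi^*H\hat\Psi)^{1/2}$. The Born average of $\hat\Psi^*H\hat\Psi$ is $1+\eta$ times the sum of two errors $\mathcal E$ from Step 2. Hence the mean trace distance is at most
$$C\sqrt{\delta+\kappa_1^\ell}.\tag{A.9}$$

*Step 4: sampling.* Consider the ideal sampler that uses the exact conditional states. At every stage, its record and string have the output law of the circuit processed so far. Indeed, a gate does not change the joint law of the record and the other $n-2$ bits, and the two remaining bits are redrawn from their correct conditional law. A measurement only copies a bit into the record.

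Couple the ideal and the actual sampler optimally at each gate. Under the ideal sampler, the gates of the network being estimated have the Born law once the outcomes are absorbed. So (A.9) bounds the probability that the first disagreement occurs at any given gate. There are $m\le nT/2$ gates. For suitable constants, the choices $\delta=c(\varepsilon/m)^2$ and $\ell=\lceil C\log(2m/\varepsilon)\rceil$ make the total disagreement probability at most $\varepsilon$.

Each call makes at most $12M$ recursive calls, and $M$ is constant. The running time is therefore $(12M)^\ell\,\mathrm{poly}(n,T,1/\delta)$, which is polynomial.

Finite precision suffices throughout. Each gate in the recursion is an input gate or a fresh Haar matrix, multiplied by boundedly many fixed unitaries. Reading it to $O(\log(1/\delta))$ bits perturbs the returned matrix by at most $\delta$. Adding $\delta I$ restores membership in $\mathcal K$, and only changes the constant in Step 2. ∎

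**Proof of Corollary 3.2.1.** Run the ideal sampler backward from $z$. At a gate $U_g$, let $\hat\Psi$ be the conditional state of its outputs and let $x$ be their current bits. The reverse step draws the earlier bits $x'$ from $U_g^*\hat\Psi$. The probability of the configuration after the gate, divided by the probability of the configuration before it, equals
$$|\hat\Psi_x|^2\big/|(U_g^*\hat\Psi)_{x'}|^2 .$$
Measurement steps leave the probability unchanged, and the initial probability is one. The product of these $m$ ratios is therefore $P(z)$.

Let $\zeta=\varepsilon/(40m)$. Each numerator or denominator is below $\zeta$ with probability at most $4\zeta$. Choose $\delta$ and $\ell$ so that (A.9) is at most $\zeta^3$, and run the reverse chain with the estimated states. By the coupling above and Markov's inequality, with probability at least $1-10m\zeta$ the two chains agree and all $2m$ factors have relative error at most $\zeta$. On this event, the product of the estimated ratios is within a factor $1\pm\varepsilon$ of $P(z)$. ∎
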